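\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title[]{Blowup rates for the mass-critical NLS far above the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a dichotomy for $H^{1}$ solutions of the focusing, mass-critical nonlinear Schr{\"o}dinger equation that blow up at a finite time $T$, in dimensions $d \geq 7$. There is no restriction on the mass, no symmetry, and no spectral hypothesis. Either the mass concentrates within a radius $O(T - t)$ and leaves an $H^{1}$ residue, or the radius of concentration is at least $\sqrt{T - t}$ up to a power of a logarithm and the blowup is stable. Below twice the mass of the ground state, every blowup solution with nonpositive energy satisfies $\| \nabla u(t) \|_{L^{2}} \leq |\log(T - t)|^{\kappa} (T - t)^{-1/2}$ near $T$, for any $\kappa > \frac{1}{d - 6}$.
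\end{abstract}
\maketitle

\section{Introduction}
Consider the focusing, mass-critical nonlinear Schr{\"o}dinger equation
\begin{equation}\label{nls}
i u_{t} + \Delta u = -|u|^{\frac{4}{d}} u, \qquad u(0) = u_{0} \in H^{1}(\R^{d}).
\end{equation}
Its solutions conserve the mass and the energy,
\begin{equation}
M(u) = \int |u|^{2} dx, \qquad E(u) = \frac{1}{2} \int |\nabla u|^{2} dx - \frac{1}{q} \int |u|^{q} dx, \qquad q = 2 + \frac{4}{d}.
\end{equation}
The rescaling $u \mapsto \lambda^{d/2} u(\lambda^{2} t, \lambda x)$ maps solutions to solutions of the same mass.

Each $u_{0} \in H^{1}$ generates a unique solution on a maximal interval $[0, T)$, which depends continuously on $u_{0}$ on compact subintervals, see \cite{Caz}, \cite{CW}. In particular, $T$ is a lower semicontinuous function of $u_{0}$. We say that $u$ blows up if $T < \infty$. In that case scaling forces
\begin{equation}\label{ss}
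\| \nabla u(t) \|_{L^{2}} \gtrsim (T - t)^{-1/2}.
\end{equation}

\begin{definition}[Stable blowup]
The blowup of $u$ is stable if, whenever $u_{0, k} \rightarrow u_{0}$ in $H^{1}$, the corresponding maximal times satisfy $T_{k} \rightarrow T$.
\end{definition}

Let $Q$ be the ground state, the positive radial solution of $\Delta Q + Q^{1 + \frac{4}{d}} = Q$. The sharp Gagliardo--Nirenberg inequality of \cite{Wei},
\begin{equation}\label{gn}
\| f \|_{L^{q}}^{q} \leq \frac{q}{2} \Big( \frac{M(f)}{M(Q)} \Big)^{2/d} \| \nabla f \|_{L^{2}}^{2},
\end{equation}
rules out blowup when $M(u) < M(Q)$, and by \cite{Dod1} all such solutions scatter. When $M(u) = M(Q)$, the only blowup solutions are pseudoconformal transforms of the soliton, see \cite{Mer}, and see \cite{Dod3} for $L^{2}$ data. These satisfy $\| \nabla u(t) \|_{L^{2}} \sim (T - t)^{-1}$. Above this mass, \cite{Gla} shows that every solution with negative energy and finite variance blows up, but the argument does not say how fast.

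The question of the rate is well understood when
\begin{equation}\label{small}
M(Q) < M(u) < M(Q) + \alpha, \qquad \alpha > 0 \quad \text{small}.
\end{equation}
In this range, \cite{MR1}, \cite{MR2}, \cite{MR3}, \cite{MR4}, \cite{MR5}, and \cite{Rap} prove that there are two regimes,
\begin{equation}\label{mr}
\| \nabla u(t) \|_{L^{2}} \gtrsim \frac{1}{T - t} \qquad \text{or} \qquad \| \nabla u(t) \|_{L^{2}} \sim \Big( \frac{\log |\log (T - t)|}{T - t} \Big)^{1/2}.
\end{equation}
In the first regime, the part of the solution that does not concentrate lies in $H^{1}$. The second regime is open in $H^{1}$, and contains all solutions of negative energy. The solutions constructed in \cite{BW} belong to the first regime, and their instability is studied in \cite{MRS}. Building on this theory, \cite{Fan} and \cite{Dod2} showed that any non-scattering $L^{2}$ solution satisfying $(\ref{small})$ converges weakly to $Q$ along a sequence of times, modulo symmetries.

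All of these results expand the solution around $Q$, which is why $\alpha$ must be small. They also depend on a spectral property of the linearized operator. This property is proved in \cite{MR1} for $d = 1$, and has been checked with numerical assistance for $d \leq 10$, and for radial functions when $d \leq 12$, see \cite{FMR}, \cite{YRZ}.

Much less is known for larger mass, see the survey \cite{MMRS}. Limiting profiles along sequences of times were found in \cite{Naw}. Recently, \cite{KK} showed that the self-similar rate in $(\ref{ss})$ never occurs, and obtained the log-log correction to this lower bound for radial solutions. The distribution of mass at the blowup time is described by Theorem $1.2$ of \cite{Zha}.

\begin{theorem}[\cite{Zha}]\label{tz}
Suppose $u$ solves $(\ref{nls})$ and blows up at $T < \infty$. Then there are $u^{\ast} \in L^{2}$, distinct points $a_{1}, \dots, a_{J}$, $J \geq 1$, and numbers $m_{j} \geq M(Q)$ such that, as $t \nearrow T$,
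\begin{equation}
|u(t)|^{2} dx \rightharpoonup |u^{\ast}|^{2} dx + \sum_{j = 1}^{J} m_{j} \delta_{a_{j}}
\end{equation}
against bounded continuous functions. Moreover, $u(t) \rightharpoonup u^{\ast}$ in $L^{2}$, and the convergence is strong outside any neighborhood of $\{ a_{1}, \dots, a_{J} \}$.
\end{theorem}

In this paper we show that in high dimensions, the two regimes in $(\ref{mr})$ persist at every mass. For large mass, several bubbles may collapse at one point, and each may be much smaller than the cluster they form, as in \cite{MaR}. We therefore measure the size of the clusters.

\begin{definition}[Radius of concentration]\label{drho}
For $0 < \mu < M(Q)$, let $\rho_{\mu}(t)$ be the infimum of those $\rho > 0$ for which there exist $z_{1}, \dots, z_{J}$, with $z_{j}$ at least as close to $a_{j}$ as to any other $a_{i}$, such that
\begin{equation}\label{rho}
\int_{|x - z_{j}| \leq \rho} |u(t, x)|^{2} dx \geq m_{j} - \mu, \qquad j = 1, \dots, J.
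\end{equation}
\end{definition}

By Theorem $\ref{tz}$, $\rho_{\mu}(t) \rightarrow 0$ as $t \nearrow T$.

\begin{theorem}\label{tmain}
Let $d \geq 7$, and suppose $u$ solves $(\ref{nls})$ and blows up at $T < \infty$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] The residue $u^{\ast}$ lies in $H^{1}$, $\| \nabla u(t) \|_{L^{2}} \gtrsim (T - t)^{-1}$, and there is $C < \infty$ such that for all $j$ and all $A \geq 1$,
\begin{equation}\label{conf}
\liminf_{t \nearrow T} \int_{|x - a_{j}| \leq A (T - t)} |u(t, x)|^{2} dx \geq m_{j} - \frac{C}{A^{2}}.
\end{equation}
In particular, $\rho_{\mu}(t) \lesssim_{\mu} T - t$ for every $\mu$.

\item[(ii)] For every $0 < \mu < M(Q)$ and $\kappa > 1$, and all $t$ sufficiently close to $T$,
\begin{equation}
\rho_{\mu}(t) \geq \frac{\sqrt{T - t}}{|\log(T - t)|^{\kappa}}.
\end{equation}
\end{enumerate}
In case (ii) the blowup is stable.
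\end{theorem}

Thus a blowup solution that is a limit of global solutions must be of type (i), and blowup is stable whenever $u^{\ast} \notin H^{1}$.

When $M(u) < 2 M(Q)$ there is room for only one bubble, and the dichotomy becomes a statement about $\| \nabla u(t) \|_{L^{2}}$.

\begin{theorem}\label{tone}
Let $d \geq 7$ and $\eta > 0$. There is $c = c(d, \eta) > 0$ such that if $u$ solves $(\ref{nls})$, $M(u) \leq 2 M(Q) - 4 \eta$, and $u$ blows up at $T < \infty$, then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $E(u) > 0$, and
\begin{equation}\label{fast}
\| \nabla u(t) \|_{L^{2}} \geq \frac{c}{\sqrt{E(u)} \, (T - t)} \qquad \text{when} \qquad T - t \leq \min \Big\{ \frac{T}{2}, \frac{c}{E(u)} \Big\}.
\end{equation}

\item[(ii)] For every $\kappa > \frac{1}{d - 6}$ and all $t$ sufficiently close to $T$,
\begin{equation}\label{slow}
\| \nabla u(t) \|_{L^{2}} \leq \frac{|\log(T - t)|^{\kappa}}{\sqrt{T - t}}.
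\end{equation}
\end{enumerate}
The set of $u_{0}$ with $M(u_{0}) < 2 M(Q)$ whose solution blows up as in (ii) is open in $H^{1}$.
\end{theorem}

In particular, $(\ref{slow})$ holds for all solutions with negative energy, finite variance, and mass below $2 M(Q)$. By $(\ref{ss})$, it is sharp up to the logarithm. To our knowledge, it is the first upper bound on the blowup rate of negative energy solutions that does not require the mass to be close to $M(Q)$. For $d \geq 13$ it appears to be new even under $(\ref{small})$.

In the same range, the singular part is strongly compact along every sequence of times.

\begin{theorem}\label{tcomp}
Let $u$ be as in Theorem $\ref{tone}$, and let $\lambda(t) = \| \nabla u(t) \|_{L^{2}}^{-1}$. There is $x(t) \in \R^{d}$ such that every sequence $t_{n} \nearrow T$ has a subsequence along which
\begin{equation}
\lambda(t_{n})^{d/2} (u(t_{n}) - u^{\ast})(\lambda(t_{n}) x + x(t_{n})) \rightarrow \phi \qquad \text{in} \qquad L^{2},
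\end{equation}
for some $\phi \in H^{1}$ with $M(\phi) = M(u) - M(u^{\ast})$ and $E(\phi) \leq 0$.
\end{theorem}

\begin{remark}
We do not recover the log-log correction, we do not show that $\phi$ is a soliton, and we do not treat $d \leq 6$ or data in $L^{2}$. Theorems $\ref{tmain}$ and $\ref{tcomp}$ use Theorem $\ref{tz}$. Theorem $\ref{tone}$ does not.
\end{remark}

The proofs use no profile and no modulation theory. We show that a suitably truncated variance is concave in time, up to an error that is scale invariant and \emph{superlinear in the variance itself}. Superlinearity allows the estimate to be iterated through $|\log(T - t)|$ scales. It comes from a Hardy inequality for the weight $|x|^{\gamma}$. This inequality holds for $\gamma < d$, and gives a superlinear error for $\gamma > 6$, which is the reason for the restriction $d \geq 7$.

Several ingredients are taken from earlier work. The use of the sign of the exterior energy in a truncated virial identity goes back to \cite{OT}, see also \cite{Naw}. Virial weights growing faster than $|x|^{2}$ were used in high dimensions in \cite{Tao}. Almost concavity of a truncated variance, at a fixed scale, is a main tool of \cite{Zha}, and we also borrow from that paper the use of Strichartz estimates in the layer where the weight degenerates.

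\section{A preliminary reduction}
In this section we state the main estimate and reduce the theorems to it, by means of two lemmas.

Fix $d \geq 7$, an exponent $6 < \gamma < d$, a bound $M_{0}$, an integer $J$, and $0 < m_{0} < M(Q)$. Put
\begin{equation}
\sigma = \frac{\gamma - 6}{2}.
\end{equation}
All solutions lie in $C_{t} H^{1}$ and have mass at most $M_{0}$. Let $0 < r_{0} \leq \infty$, and let $Z \subset \R^{d}$ be a nonempty set of at most $J$ points, at mutual distances at least $r_{0}$. Write
\begin{equation}
\delta = \delta(x) = \operatorname{dist}(x, Z), \qquad \E = \max \{ E(u), 0 \} + r_{0}^{-2}.
\end{equation}
Constants in Sections $2$--$4$ may depend on $d$, $\gamma$, $M_{0}$, $J$, and $m_{0}$, but never on $u$, $Z$, or $r_{0}$.

Let $\chi$ be smooth and nonincreasing, with $\chi = 1$ on $[0, 1]$ and $\chi = 0$ on $[2, \infty)$. In Section $3$ we construct a nondecreasing function $w$ such that, for some $0 < c_{1} \leq \frac{1}{2}$ and $r_{1} > 1$,
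\begin{equation}\label{w}
w(r) = c_{1} r^{\gamma - 2} \quad \text{for } r \leq 1, \qquad w(r) = 1 \quad \text{for } r \geq r_{1}.
\end{equation}
For $R > 0$, define the truncated variance and the local exterior mass,
\begin{equation}
\aligned
V_{R}(t) &= \int \delta^{2} \Big(1 - w\Big(\frac{\delta}{R}\Big)\Big) |u(t, x)|^{2} dx, \\
N_{R}(t) &= \sup_{x_{0} \in \R^{d}} \int \chi\Big(\frac{|x - x_{0}|}{r_{0}}\Big) \Big(1 - \chi\Big(\frac{4 \delta}{R}\Big)\Big) |u(t, x)|^{2} dx.
\endaligned
\end{equation}
Then $V_{R}$ is nondecreasing in $R$, $N_{R}$ is nonincreasing in $R$, and for any $K \geq 2$,
\begin{equation}\label{basic}
\int_{\delta \leq R} \delta^{2} |u|^{2} \leq 2 V_{R}, \qquad \sum_{i \in \mathbb{Z}} \frac{V_{K^{i} R}}{(K^{i} R)^{2}} \leq 2 r_{1}^{2} M_{0}, \qquad N_{R/2} \leq N_{R} + C \frac{V_{R}}{R^{2}}.
\end{equation}

\begin{theorem}\label{tkey}
For every sufficiently large $K$ there exist $H \geq 1$, $y_{0} > 0$, and $C < \infty$ with the following property. Suppose $0 < h \leq H R^{2}$, $u$ is a solution on $[t_{0} - h, t_{0} + h]$, and
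\begin{equation}\label{hyp}
N_{R}(t_{0}) \leq m_{0}, \qquad y := \frac{V_{R}(t_{0})}{R^{2}} + \E R^{2} \leq y_{0}.
\end{equation}
Then
\begin{gather}
N_{R}(t) \leq N_{R}(t_{0}) + C \sqrt{y} \qquad \text{for} \qquad |t - t_{0}| \leq h, \label{kN} \\
\int_{|t - t_{0}| \leq h/2} \int_{\delta \geq R/4} \Big( |\nabla u|^{2} + \frac{|u|^{2}}{\delta^{2}} \Big) dx dt \leq C \frac{R^{2}}{h} y. \label{kD}
\end{gather}
If $h = H R^{2}$, then in addition
\begin{gather}
\int_{R/2 \leq \delta \leq r} |u(t_{0}, x)|^{2} dx \leq C \frac{r^{2}}{R^{2}} y \qquad \text{for} \qquad r \geq R, \label{kann} \\
V_{KR}(t_{0}) \leq 2 V_{R}(t_{0}) + C \E R^{4}, \label{kdouble} \\
V_{2R}(t) \leq C R^{2} y \qquad \text{for} \qquad |t - t_{0}| \leq h, \label{kV} \\
\frac{2}{5} V_{2R}(t_{0} - h) + \frac{3}{5} V_{2R}\Big(t_{0} + \frac{2h}{3}\Big) \leq V_{R}(t_{0}) + C R^{2} (y^{1 + \sigma} + \E R^{2}). \label{kchord}
\end{gather}
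\end{theorem}

Theorem $\ref{tkey}$ is proved in Sections $3$ and $4$. Its essential features are that the factor $2$ in $(\ref{kdouble})$ does not depend on $K$, and that the coefficient of $V_{R}(t_{0})$ in $(\ref{kchord})$ is exactly one.

Given $0 < \epsilon < \frac{1}{2}$, fix a large $K$ with $K^{2 \epsilon} \geq 2$, and the corresponding $H$ and $y_{0}$. Constants in the next two lemmas also depend on $\epsilon$. The first lemma says that a long lifespan forces the neck around a concentrated cluster to be nearly empty.

\begin{lemma}\label{lneck}
There is $c > 0$ such that if $u$ is a solution on $[t_{0} - H R^{2}, t_{0} + H R^{2}]$, $N_{\rho}(t_{0}) \leq m_{0}$, and $\frac{\rho}{R} + \E R^{2} \leq c$, then
\begin{equation}\label{neck}
\frac{V_{R}(t_{0})}{R^{2}} \lesssim \Big( \frac{\rho}{R} \Big)^{2 - 2 \epsilon} + \E R^{2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $R_{i} = K^{-i} R$. By $(\ref{basic})$ and the pigeonhole principle, if $c$ is small there is $i \geq 0$ with $\rho \leq R_{i} \lesssim \rho$ and $V_{R_{i}}(t_{0}) \leq \frac{y_{0}}{2} R_{i}^{2}$. We claim that
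\begin{equation}\label{neck2}
V_{R_{j}}(t_{0}) \leq 2^{i - j} V_{R_{i}}(t_{0}) + C \E R_{j}^{4}, \qquad j = i, i - 1, \dots, 0.
\end{equation}
Indeed, if $(\ref{neck2})$ holds for $j$ and $c$ is small, then $(\ref{hyp})$ holds at radius $R_{j}$, and $(\ref{kdouble})$ gives $(\ref{neck2})$ for $j - 1$. Now take $j = 0$ and use $2^{i} \leq (R/\rho)^{2 \epsilon}$.
\end{proof}

The second lemma propagates smallness backward from a time near $T$. For a solution on $[0, T)$, $T < \infty$, set
\begin{equation}\label{vn}
R(\tau) = \sqrt{\frac{\tau}{2H}}, \qquad v(\tau) = \frac{1}{\tau} V_{R(\tau)}(T - \tau), \qquad n(\tau) = N_{R(\tau)}(T - \tau).
\end{equation}

\begin{lemma}\label{lback}
Given $\eta, c_{\ast} > 0$, there exist $c > 0$ and $C < \infty$ such that the following holds. Suppose $0 < \tau_{1} \leq \tau_{\ast} := \min \{ \frac{T}{2}, \frac{c}{\E} \}$, $\Lambda = 1 + \log \frac{T}{\tau_{1}}$, and
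\begin{equation}
n(\tau_{1}) \leq m_{0} - \eta, \qquad v(\tau_{1}) \leq b, \qquad \Lambda b^{\sigma} \leq c.
\end{equation}
Suppose also that one of these conditions holds:
\begin{enumerate}
\item[(a)] $\Lambda \sqrt{b} \leq c$;
\item[(b)] whenever $N_{R}(t) \leq m_{0}$ and $R^{-2} V_{R}(t) + \E R^{2} \leq c_{\ast}$, one has $N_{R}(t) \leq m_{0} - \eta$.
\end{enumerate}
Then
\begin{equation}\label{back}
v(\tau) \leq C (b + \E \tau), \qquad n(\tau) \leq m_{0}, \qquad \text{for all} \qquad \tau_{1} \leq \tau \leq \tau_{\ast}.
\end{equation}
\end{lemma}
\begin{proof}
For $k \geq 0$ let $\tau_{k} = (\frac{3}{2})^{k - 1} \tau_{1}$ and $v_{k} = v(\tau_{k})$. Suppose that $k \geq 1$, $\tau_{k} \leq \tau_{\ast}$, and
\begin{equation}\label{ind}
v_{i} \leq A (b + \E \tau_{i}), \qquad n(\tau_{i}) \leq m_{0}, \qquad 1 \leq i \leq k,
\end{equation}
where $A \geq 1$ will be chosen before $c$. This is true for $k = 1$. Note that $k \leq 3 \Lambda$.

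If $c$ is small, Theorem $\ref{tkey}$ applies with $t_{0} = T - \tau_{i}$, $R = R(\tau_{i})$, and $h = \frac{\tau_{i}}{2}$, and its parameter is $y_{i} \sim v_{i} + \E \tau_{i}$. Since $R(\tau_{i \pm 1}) \leq 2 R(\tau_{i})$, dividing $(\ref{kchord})$ by $\tau_{i}$ gives
\begin{equation}
\frac{3}{5} v_{i + 1} + \frac{2}{5} v_{i - 1} \leq v_{i} + C (v_{i}^{1 + \sigma} + \E \tau_{i}).
\end{equation}
Equivalently, with a new constant,
\begin{equation}
v_{i + 1} - \frac{2}{3} v_{i} \leq v_{i} - \frac{2}{3} v_{i - 1} + C (v_{i}^{1 + \sigma} + \E \tau_{i}).
\end{equation}
Let $S = b + C \sum_{i = 1}^{k} (v_{i}^{1 + \sigma} + \E \tau_{i})$. Summing and using $v_{0} \geq 0$, we find $v_{i + 1} \leq \frac{2}{3} v_{i} + S$ for $1 \leq i \leq k$. Hence $v_{k + 1} \leq 3 S$, and by $(\ref{ind})$,
\begin{equation}
v_{k + 1} \leq C_{1} \big(1 + A^{1 + \sigma} (\Lambda b^{\sigma} + (\E \tau_{k})^{\sigma})\big) (b + \E \tau_{k}),
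\end{equation}
with $C_{1} \geq 1$ independent of $A$. Taking $A = 2 C_{1}$ and then $c$ small proves the first bound in $(\ref{ind})$ for $i = k + 1$.

By $(\ref{kN})$, $n(\tau) \leq n(\tau_{i}) + C \sqrt{y_{i}}$ for $\tau_{i} \leq \tau \leq \tau_{i + 1}$. In case (a), $\sum_{i \leq k} \sqrt{y_{i}} \lesssim \Lambda \sqrt{b} + \sqrt{c}$, so the total increase of $n$ is at most $\eta$. In case (b), $n(\tau_{k}) \leq m_{0} - \eta$ and $C \sqrt{y_{k}} \leq \eta$. In either case $n \leq m_{0}$ on $[\tau_{k}, \tau_{k + 1}]$, which closes the induction. The bound on $v$ between the $\tau_{k}$ follows from $(\ref{kV})$.
\end{proof}

\section{A localized virial estimate}
For a real weight $a \in C^{4}$ that is bounded along with its first four derivatives, an $H^{1}$ solution satisfies the virial identities
\begin{equation}\label{vir}
\aligned
\frac{d}{dt} \int a |u|^{2} &= 2 \operatorname{Im} \int \bar{u} \, \nabla a \cdot \nabla u, \\
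\frac{d^{2}}{dt^{2}} \int a |u|^{2} &= 4 \int \nabla^{2} a (\nabla u, \nabla \bar{u}) - \int \Delta^{2} a \, |u|^{2} - \frac{4}{d + 2} \int \Delta a \, |u|^{q}.
\endaligned
\end{equation}
The first identity holds for any bounded Lipschitz weight. We will also need a local form of $(\ref{gn})$, obtained by averaging over translates of a cutoff as in \cite{Dod1}, \cite{Dod2}.

\begin{lemma}\label{lgn}
If $m < M(Q)$, $0 < r \leq \infty$, and $f \in H^{1}$ has mass at most $m$ in every ball of radius $r$, then
\begin{equation}
E(f) \geq c_{m} \| \nabla f \|_{L^{2}}^{2} - C_{m} r^{-2} M(f).
\end{equation}
\end{lemma}
\begin{proof}
For $r = \infty$ this is $(\ref{gn})$. Otherwise, take $0 \leq \zeta \leq 1$ smooth and supported in the unit ball, with $\int \zeta^{q} > (m/M(Q))^{2/d} \int \zeta^{2}$. Apply $(\ref{gn})$ to $\zeta(\frac{x - x_{0}}{r}) f$ and integrate in $x_{0}$. The cross term integrates to zero, leaving
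\begin{equation*}
\| f \|_{L^{q}}^{q} \int \zeta^{q} \leq \frac{q}{2} \Big( \frac{m}{M(Q)} \Big)^{2/d} \Big( \| \nabla f \|_{L^{2}}^{2} \int \zeta^{2} + r^{-2} M(f) \int |\nabla \zeta|^{2} \Big). \qedhere
\end{equation*}
\end{proof}

Now we construct the weight. For a small $\nu > 0$, let $g(r) = g_{0}(\nu \log r)$, where $g_{0} : \R \rightarrow [2, \gamma]$ is smooth, $g_{0} = \gamma$ on $(-\infty, 1]$, and $g_{0} = 2$ on $[2, \infty)$. Define $\psi$ and $w$ by
\begin{equation}
r \psi'(r) = g(r) \psi(r), \qquad \psi(r) = r^{2} \quad \text{for } r \geq r_{1} := e^{2/\nu}, \qquad w(r) = \frac{\psi(r)}{r^{2}}.
\end{equation}
Then $w$ is nondecreasing and satisfies $(\ref{w})$. Regarding $\psi$ as a radial function on $\R^{d}$,
\begin{equation}\label{psi}
\aligned
\frac{\psi'}{r} &= g w, \qquad \psi'' = (g (g - 1) + O(\nu)) w, \\
\Delta^{2} \psi &= \big(g (g - 2)(d + g - 2)(d + g - 4) + O(\nu)\big) \frac{w}{r^{2}}.
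\endaligned
\end{equation}

We have no information about the solution inside a cluster, so $\psi$ must be flattened near the origin. Let $\xi(r) = \chi(r/L)$, with $L \geq 2$ so large that $r |\xi''(r)| \leq 1$. For $0 < \theta \leq \frac{1}{4L}$, put
\begin{equation}
\psi_{\theta}(r) = \psi\Big( \big(r - \theta \xi(r/\theta)\big)_{+} \Big), \qquad s(r) = \min \Big\{ 1, \Big(\frac{r}{\theta} - 1\Big)_{+} \Big\}, \qquad \beta_{\theta} = s^{\gamma - 1} w.
\end{equation}
Then $\psi_{\theta} \in C^{4}$, $\psi_{\theta} = 0$ for $r \leq \theta$, $\psi_{\theta} = c_{1} (r - \theta)^{\gamma}$ for $\theta \leq r \leq 2 \theta$, and $\psi_{\theta} = \psi$ for $r \geq 2 L \theta$. For $r > 1$,
\begin{equation*}
\frac{d^{2}}{dr^{2}} (r - \xi)^{\gamma} = \gamma (r - \xi)^{\gamma - 2} \big[ (\gamma - 1)(1 - \xi')^{2} - (r - \xi) \xi'' \big] \geq \gamma (r - \xi)^{\gamma - 2}.
\end{equation*}
Therefore, uniformly in $\theta$,
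\begin{equation}\label{flat}
\nabla^{2} \psi_{\theta} \gtrsim \beta_{\theta} \operatorname{Id}, \qquad 0 \leq \Delta \psi_{\theta} \lesssim s^{\gamma - 2} w, \qquad |\psi_{\theta} - \psi| \lesssim \theta^{\gamma}.
\end{equation}

\begin{lemma}\label{lhardy}
If $\nu$ is small, depending on $d$ and $\gamma$, then for all $f \in H^{1}$,
\begin{equation}\label{hardy}
\int 4 \nabla^{2} \psi_{\theta}(\nabla f, \nabla \bar{f}) - \Delta^{2} \psi_{\theta} |f|^{2} \geq c \int \Big( \beta_{\theta} |\nabla f|^{2} + \frac{w}{r^{2}} |f|^{2} \Big) - C \theta^{\gamma - 4} M(f).
\end{equation}
\end{lemma}
\begin{proof}
Let $k(r) = \frac{1}{2} (d + g - 4)(1 - \chi(\frac{r}{2 L \theta}))$. Expanding $\int \psi_{\theta}'' |\partial_{r} f + \frac{k}{r} f|^{2} \geq 0$ and integrating by parts,
\begin{equation}\label{hardy2}
4 \int \psi_{\theta}'' |\partial_{r} f|^{2} \geq \int P |f|^{2}, \qquad P = 4 \operatorname{div} \Big( k \psi_{\theta}'' \frac{x}{r^{2}} \Big) - 4 \frac{k^{2} \psi_{\theta}''}{r^{2}}.
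\end{equation}
For $r \geq 4 L \theta$ we have $P = (g (g - 1)(d + g - 4)^{2} + O(\nu)) \frac{w}{r^{2}}$. Since
\begin{equation*}
(g - 1)(d + g - 4) - (g - 2)(d + g - 2) = d - g,
\end{equation*}
$(\ref{psi})$ implies that in this region,
\begin{equation}
P - \Delta^{2} \psi_{\theta} = \big(g (d + g - 4)(d - g) + O(\nu)\big) \frac{w}{r^{2}} \gtrsim \frac{w}{r^{2}}.
\end{equation}
Here we used $2 \leq g \leq \gamma < d$. For $r \leq 4 L \theta$, each of $P$, $\Delta^{2} \psi_{\theta}$, and $\frac{w}{r^{2}}$ is $O(\theta^{\gamma - 4})$. Apply $(\ref{hardy2})$ to all but a small fixed fraction of the Hessian term, and apply $(\ref{flat})$ to the rest.
\end{proof}

Fix such a $\nu$. The exterior of the clusters will be measured by
\begin{equation}
D(t) = \int \beta_{\theta}(\delta) |\nabla u(t, x)|^{2} + \frac{w(\delta)}{\delta^{2}} |u(t, x)|^{2} dx.
\end{equation}

\begin{lemma}\label{lvir}
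There exist $\ell > r_{1}$, $\epsilon_{0} > 0$, $c > 0$, and $C < \infty$, independent of $\theta$, with the following property. Suppose $r_{0} \geq 10 \ell$, $h_{\pm} > 0$, and that on $[-h_{-}, h_{+}]$,
\begin{equation}\label{boot}
\int_{\theta \leq \delta \leq 2 \ell} |u(t, x)|^{2} dx \leq \epsilon_{0}, \qquad N_{4 \ell}(t) \leq m_{0} + \epsilon_{0}.
\end{equation}
Let $\omega$ be the tent function with $\omega(0) = 1$ and $\omega(-h_{-}) = \omega(h_{+}) = 0$. Then
\begin{equation}\label{chord}
\aligned
\frac{h_{+} V_{1}(-h_{-}) + h_{-} V_{1}(h_{+})}{h_{+} + h_{-}} &+ \frac{c \, h_{+} h_{-}}{h_{+} + h_{-}} \int_{-h_{-}}^{h_{+}} \omega D \, dt \\
&\leq V_{1}(0) + C (1 + h_{+} + h_{-})^{2} (\E + \theta^{\gamma - 4}).
\endaligned
\end{equation}
\end{lemma}
\begin{proof}
Let $\tilde{V}(t) = \int (\delta^{2} - \psi_{\theta}(\delta)) |u|^{2}$. The weight is $C^{4}$ and is supported in the disjoint balls of radius $r_{1}$ about the points of $Z$. By $(\ref{flat})$, $|\tilde{V} - V_{1}| \lesssim \theta^{\gamma}$. By $(\ref{vir})$,
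\begin{equation}\label{v2}
\tilde{V}'' = 16 E(u) - \int \Big( 4 \nabla^{2} \psi_{\theta}(\nabla u, \nabla \bar{u}) - \Delta^{2} \psi_{\theta} |u|^{2} \Big) + \frac{4}{d + 2} \int \Delta \psi_{\theta} |u|^{q},
\end{equation}
where $\psi_{\theta}$ is centered at the nearest point of $Z$. On $\{ \delta \geq r_{1} \}$ we simply have $\nabla^{2} \psi_{\theta} = 2 \operatorname{Id}$.\medskip

\noindent \emph{The far region.} Choose a smooth function $\alpha(r)$, equal to $0$ for $r \leq r_{1}$ and to $\frac{\pi}{2}$ for $r \geq \ell$, with $|\alpha'| \lesssim (r \log \frac{\ell}{r_{1}})^{-1}$. Let $u_{z} = \cos(\alpha(|x - z|)) u$ for $z \in Z$, and $u_{\infty} = \sin(\alpha(\delta)) u$. Pointwise,
\begin{equation}\label{ims}
|u|^{2} = \sum_{z} |u_{z}|^{2} + |u_{\infty}|^{2}, \qquad |\nabla u|^{2} = \sum_{z} |\nabla u_{z}|^{2} + |\nabla u_{\infty}|^{2} - \alpha'(\delta)^{2} |u|^{2}.
\end{equation}
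Apply Lemma $\ref{lhardy}$ to each $u_{z}$. Take $\epsilon_{0} \leq \frac{1}{4} (M(Q) - m_{0})$. Then by $(\ref{boot})$, $u_{\infty}$ has mass at most $\frac{1}{2} (m_{0} + M(Q))$ in every ball of radius $r_{0}$. By Lemma $\ref{lgn}$, and Hardy's inequality at each point of $Z$,
\begin{equation}
8 \| \nabla u_{\infty} \|_{L^{2}}^{2} - \frac{8d}{d + 2} \int_{\delta \geq \ell} |u|^{q} \geq 16 E(u_{\infty}) \geq c \int \Big( |\nabla u_{\infty}|^{2} + \frac{|u_{\infty}|^{2}}{\delta^{2}} \Big) - C r_{0}^{-2}.
\end{equation}
These constants do not depend on $\ell$ or $\epsilon_{0}$. The last term in $(\ref{ims})$ contributes $O((\log \frac{\ell}{r_{1}})^{-2} D)$, which is absorbed by fixing $\ell$ large. Thus
\begin{equation}
\tilde{V}'' + c D \leq C (\E + \theta^{\gamma - 4}) + C \int_{\theta \leq \delta \leq \ell} s(\delta)^{\gamma - 2} w(\delta) |u|^{q}.
\end{equation}

\noindent \emph{The intermediate region.} For $2 \theta \leq r \leq \ell$, the H{\"o}lder and Sobolev inequalities on an annulus give
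\begin{equation}
\int_{r \leq \delta \leq 2r} |u|^{q} \lesssim \epsilon_{0}^{2/d} \int_{r \leq \delta \leq 2r} \Big( |\nabla u|^{2} + \frac{|u|^{2}}{\delta^{2}} \Big).
\end{equation}
On such an annulus $\beta_{\theta} = w \sim w(r)$. Summing over $r = 2^{j} \theta$, $j \geq 1$, and taking $\epsilon_{0}$ small,
\begin{equation}\label{v3}
\tilde{V}'' + c D \leq C (\E + \theta^{\gamma - 4}) + C \mathcal{P}, \qquad \mathcal{P} = \theta^{\gamma - 2} \int_{\theta \leq \delta \leq 2 \theta} s(\delta)^{\gamma - 2} |u|^{q}.
\end{equation}

\noindent \emph{The degenerate layer.} In $\mathcal{P}$ the weight is $s^{\gamma - 2}$, while in $D$ it is $s^{\gamma - 1}$, so we cannot argue at a fixed time. Following \cite{Zha}, we use Strichartz estimates to show that for every $\epsilon' > 0$ and every interval $I \subset [-h_{-}, h_{+}]$,
\begin{equation}\label{layer}
\int_{I} \mathcal{P} \, dt \leq \epsilon' \int_{I} D \, dt + C_{\epsilon'} \theta^{\gamma - 4} (\theta^{2} + |I|).
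\end{equation}
Consider one point of $Z$, translate it to the origin, and rescale so that the layer is $1 \leq |x| \leq 2$. Let $\tilde{D} = \int_{1 \leq |x| \leq 3} (|x| - 1)^{\gamma - 1} |\nabla u|^{2}$. For dyadic $p \leq 1$, let $\zeta_{p}$ be a radial cutoff equal to one where $\frac{p}{2} \leq |x| - 1 \leq p$ and supported where $\frac{p}{4} \leq |x| - 1 \leq 2p$. Then $f = \zeta_{p} u$ solves
\begin{equation}
i f_{t} + \Delta f = -|u|^{\frac{4}{d}} f + G, \qquad G = [\Delta, \zeta_{p}] u, \qquad \| G \|_{L^{2}} \lesssim p^{-\frac{\gamma + 1}{2}} \tilde{D}^{1/2} + p^{-2}.
\end{equation}
Split $I$ into at most $1 + \| G \|_{L_{t}^{1} L_{x}^{2}(I)}$ intervals on which $\| G \|_{L_{t}^{1} L_{x}^{2}} \leq 1$. On each of them, the endpoint Strichartz estimate of \cite{KT} and $(\ref{boot})$ give
\begin{equation}
\| f \|_{L_{t}^{2} L_{x}^{\frac{2d}{d - 2}}} \lesssim 1 + \big\| |u|^{\frac{4}{d}} f \big\|_{L_{t}^{2} L_{x}^{\frac{2d}{d + 2}}} \lesssim 1 + \epsilon_{0}^{2/d} \| f \|_{L_{t}^{2} L_{x}^{\frac{2d}{d - 2}}}.
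\end{equation}
This norm is finite because $u \in C_{t} H^{1}$, so it is $O(1)$ when $\epsilon_{0}$ is small. By interpolation with the mass, $\| f \|_{L_{t, x}^{q}} \lesssim 1$ on each interval. Hence
\begin{equation}
\int_{I} \int_{\frac{p}{2} \leq |x| - 1 \leq p} |u|^{q} dx dt \lesssim 1 + p^{-2} |I| + p^{-\frac{\gamma + 1}{2}} \int_{I} \tilde{D}^{1/2} dt.
\end{equation}
Multiply by $p^{\gamma - 2}$ and sum in $p$, which is possible since $\gamma > 5$. Then use $\tilde{D}^{1/2} \leq \epsilon' \tilde{D} + C_{\epsilon'}$, and undo the scaling. The integrals $\iint |u|^{q}$ and $\iint |\nabla u|^{2}$ are scale invariant, and $|I|$ becomes $\theta^{-2} |I|$, so this proves $(\ref{layer})$.\medskip

By $(\ref{v3})$ and $(\ref{layer})$, for $-h_{-} \leq t_{1} \leq t_{2} \leq h_{+}$,
\begin{equation}
\tilde{V}'(t_{2}) - \tilde{V}'(t_{1}) + c \int_{t_{1}}^{t_{2}} D \, dt \leq C (1 + t_{2} - t_{1})(\E + \theta^{\gamma - 4}).
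\end{equation}
Take $t_{1} = -t h_{-}$ and $t_{2} = t h_{+}$, integrate over $0 \leq t \leq 1$, and multiply by $\frac{h_{+} h_{-}}{h_{+} + h_{-}}$. Replacing $\tilde{V}$ by $V_{1}$ gives $(\ref{chord})$.
\end{proof}

\section{Proof of Theorem $\ref{tkey}$}
The statement is invariant under scaling and time translation, so we may take $t_{0} = 0$ and $R = 4 \ell$. If $y = 0$, replace it by a positive number and pass to the limit at the end. We first show that $(\ref{boot})$ follows from smallness at a single time. Because the intervals are symmetric, no bound on the first derivative of the variance is needed.

\begin{lemma}\label{ltrap}
For any $H \geq 1$ there exist $A \geq 1$ and $y_{1} > 0$ such that the following holds. Suppose $R = 4 \ell$, $0 < h \leq H R^{2}$, $u$ is a solution on $[-h, h]$, $N_{R}(0) \leq m_{0}$, and $R^{-2} V_{R}(0) + \E R^{2} \leq y$, where $0 < y \leq y_{1}$. Then $(\ref{boot})$ holds on $[-h, h]$ with $\theta = \sqrt{A y}$, and for $|t| \leq h$,
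\begin{equation}\label{trap}
V_{1}(t) + \int_{-h}^{h} (h - |t'|) D(t') dt' \lesssim_{H} y, \qquad |N_{R}(t) - N_{R}(0)| \lesssim_{H} \sqrt{y}.
\end{equation}
\end{lemma}
\begin{proof}
We choose $A$ first and $y_{1}$ afterwards. Thus we may assume that $r_{0} \geq 10 \ell$, $\theta \leq \frac{1}{4L}$, and
\begin{equation}\label{super}
\theta^{\gamma - 4} = (A y)^{1 + \sigma} \leq y.
\end{equation}
By $(\ref{basic})$, if $A$ is large, $(\ref{boot})$ holds at $t = 0$ with $\frac{\epsilon_{0}}{2}$ in place of $\epsilon_{0}$. Suppose $(\ref{boot})$ holds on $[-h', h']$ for some $0 < h' \leq h$. By continuity, it is enough to prove $(\ref{trap})$ there, and to improve $\epsilon_{0}$ to $\frac{\epsilon_{0}}{2}$.

Apply $(\ref{chord})$ with $h_{+} = h_{-} \leq h'$. Since $V_{1} \geq 0$ and $V_{1}(0) \leq R^{2} y$, $(\ref{super})$ gives
\begin{equation}\label{trap2}
\sup_{|t| \leq h'} V_{1}(t) + \mathcal{D} \leq C_{H} y, \qquad \mathcal{D} = \int_{-h'}^{h'} (h' - |t|) D(t) dt,
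\end{equation}
with $C_{H}$ independent of $A$. Therefore, for $A$ large,
\begin{equation}\label{trap3}
\int_{\theta \leq \delta \leq 1} |u(t)|^{2} \leq \frac{2 V_{1}(t)}{\theta^{2}} \leq \frac{2 C_{H}}{A} \leq \frac{\epsilon_{0}}{4}.
\end{equation}

Next let $F(t) = \int a |u|^{2}$, where $a$ is one of the weights
\begin{equation}
(1 - \chi(2 \delta)) \chi\Big(\frac{\delta}{2 \ell}\Big), \qquad \chi\Big(\frac{|x - x_{0}|}{r_{0}}\Big) \Big(1 - \chi\Big(\frac{\delta}{\ell}\Big)\Big).
\end{equation}
Both are supported in $\{ \delta \geq \frac{1}{2} \}$. Applying $(\ref{gn})$ to $(1 - \chi(4 \delta)) u$ shows that $\int_{\delta \geq 1/2} |u|^{q} \lesssim D$. Then by $(\ref{vir})$,
\begin{equation}
|F'| \lesssim D^{1/2}, \qquad |F''| \lesssim D + \E.
\end{equation}
For $0 < t \leq h'$ we have $t \int_{0}^{t/2} D \leq 2 \mathcal{D}$, and
\begin{equation*}
|F(t) - F(0)| \leq t |F'(0)| + \int_{0}^{t} (t - t') |F''(t')| dt', \qquad t |F'(0)| \leq 2 \int_{0}^{t/2} |F'| + t \int_{0}^{t/2} |F''|.
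\end{equation*}
The same argument applies to $t < 0$. Hence, uniformly in $x_{0}$,
\begin{equation}
|F(t) - F(0)| \lesssim \mathcal{D}^{1/2} + \mathcal{D} + \E h^{2} \lesssim_{H} \sqrt{y}, \qquad |t| \leq h'.
\end{equation}
The second weight gives the bound on $N_{R}$. For the first weight $F(0) \lesssim y$, so the mass in $\{ 1 \leq \delta \leq 2 \ell \}$ is $O_{H}(\sqrt{y})$. Together with $(\ref{trap3})$, this improves $(\ref{boot})$ when $y_{1}$ is small.
\end{proof}

Estimates $(\ref{kN})$ and $(\ref{kD})$ follow directly from $(\ref{trap})$. From now on $h = H R^{2}$.

To prove $(\ref{kann})$, let $F(t) = \int (1 - \chi(\frac{4 \delta}{R})) \chi(\frac{\delta}{r}) |u|^{2}$, and let $D_{R}(t)$ be the inner integral in $(\ref{kD})$. Then $F \lesssim r^{2} D_{R}$ and $|F'| \lesssim D_{R}$. Therefore $F(0) \lesssim (1 + \frac{r^{2}}{h}) \int_{|t| \leq h/2} D_{R}$, and $(\ref{kann})$ follows.

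The remaining estimates compare different radii at time zero. For $\frac{1}{2} \leq R' \leq 4 \ell K$, the weights defining $V_{R'}$ and $V_{1}$ differ by $O(\delta^{\gamma})$, and they agree when $\delta \geq 4 \ell K r_{1}$. Thus $|V_{R'} - V_{1}| \lesssim X + \theta^{\gamma}$, where
\begin{equation}
X(t) = \int \delta^{\gamma} \Big(1 - \chi\Big(\frac{\delta}{2 \theta}\Big)\Big) \chi\Big(\frac{\delta}{4 \ell K r_{1}}\Big) |u|^{2} dx.
\end{equation}
Since $X + |X'| \lesssim_{K} D$, it follows that
\begin{equation}\label{caps}
|V_{R'}(0) - V_{1}(0)| \leq C_{K} \Big( \int_{-1}^{1} D \, dt + \theta^{\gamma} \Big), \qquad \frac{1}{2} \leq R' \leq 4 \ell K,
\end{equation}
where $C_{K}$ does not depend on $H$.

By $(\ref{chord})$ with $h_{\pm} = h$,
\begin{equation}
\int_{-1}^{1} D \, dt \leq \frac{C}{H} V_{1}(0) + C_{H} (\E + y^{1 + \sigma}).
\end{equation}
If $H$ is large depending on $K$, then $(\ref{caps})$ gives $V_{KR}(0) \leq \frac{3}{2} V_{R}(0) + C (\E + y^{1 + \sigma})$. Since $y^{1 + \sigma} \leq y_{0}^{\sigma} y$, this proves $(\ref{kdouble})$ when $y_{0}$ is small.

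Finally, suppose $K \geq 8 \ell$, and rescale once more so that $2R = 1$ and $h = \frac{H}{4}$. By $(\ref{kdouble})$, if $y_{0}$ is small, the hypotheses of Lemma $\ref{ltrap}$ hold at the radius $8 \ell R = 4 \ell$, with $C y$ in place of $y$. Then $(\ref{trap})$ gives $(\ref{kV})$. Moreover, $(\ref{chord})$ with $h_{-} = h$ and $h_{+} = \frac{2h}{3}$ gives
\begin{equation}
\frac{2}{5} V_{1}(-h) + \frac{3}{5} V_{1}\Big(\frac{2h}{3}\Big) + c H \int_{-1}^{1} D \, dt \leq V_{1}(0) + C (\E + y^{1 + \sigma}),
\end{equation}
with $c$ independent of $H$. By $(\ref{caps})$, we may replace $V_{1}(0)$ by $V_{1/2}(0)$ at the cost of $C_{K} (\int_{-1}^{1} D + \theta^{\gamma})$. The integral is absorbed by the left hand side once $c H \geq C_{K}$. This proves $(\ref{kchord})$, and completes the proof of Theorem $\ref{tkey}$. $\Box$

\section{Proof of Theorem $\ref{tmain}$}
The two alternatives are clearly exclusive. Given $0 < \mu < M(Q)$, let $4 \eta = M(Q) - \mu$, $m_{0} = \mu + 3 \eta$, and $M_{0} = M(u) + 1$. Choose $r_{0} < \infty$ so that the points $a_{j}$ are $10 r_{0}$-separated, and $u^{\ast}$ has mass at most $\eta$ in every ball of radius $2 r_{0}$. In this section constants may depend on $u$.

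Suppose that $t \nearrow T$, $\rho \rightarrow 0$, and $Z = \{ z_{j} \}$ is as in Definition $\ref{drho}$. Since $m_{j} - \mu > 0$, Theorem $\ref{tz}$ implies that $z_{j} \rightarrow a_{j}$. For small fixed $r$, a ball of radius $2 r_{0}$ meets at most one ball $B(a_{j}, r)$. The mass in $B(a_{j}, r) \setminus B(z_{j}, \rho)$ is at most $\mu + \frac{\eta}{2} + o(1)$, and $u(t) \rightarrow u^{\ast}$ strongly outside the balls $B(a_{j}, r)$. Therefore, eventually,
\begin{equation}\label{adm}
N_{4 \rho}(t) \leq \mu + 2 \eta = m_{0} - \eta.
\end{equation}

\begin{lemma}\label{lconf}
Let $Z = \{ a_{1}, \dots, a_{J} \}$, and suppose that, in the notation $(\ref{vn})$,
\begin{equation}\label{crit}
v(\tau) \lesssim \tau, \qquad n(\tau) \leq m_{0}, \qquad \text{for all small } \tau > 0.
\end{equation}
Then alternative (i) holds.
\end{lemma}
\begin{proof}
Apply Theorem $\ref{tkey}$ with $t_{0} = T - \tau$, $R = R(\tau)$, and $h = \frac{\tau}{2}$, so that $y \lesssim \tau$. By $(\ref{kD})$, there is $t'$ with $|t' - t_{0}| \leq \frac{\tau}{4}$ such that $(1 - \chi(\frac{4 \delta}{R})) u(t')$ is bounded in $H^{1}$, uniformly in $\tau$. These functions converge weakly in $L^{2}$ to $u^{\ast}$, so $u^{\ast} \in H^{1}$.

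For fixed $A$ and $r$, and small $\tau$, $(\ref{basic})$ and $(\ref{kann})$ give
\begin{equation}
\int_{A \tau \leq \delta \leq r} |u(T - \tau, x)|^{2} dx \lesssim \frac{1}{A^{2}} + r^{2}.
\end{equation}
The mass in $B(a_{j}, r)$ is at least $m_{j} - o(1)$. Letting $\tau \rightarrow 0$ and then $r \rightarrow 0$ proves $(\ref{conf})$. The lower bound on $\| \nabla u \|_{L^{2}}$ follows from $(\ref{conf})$ and Hardy's inequality.
\end{proof}

Suppose that (ii) fails for some $\mu$ and some $\kappa > 1$. Then there are $\tau_{k} \rightarrow 0$ and sets $Z_{k}$ such that $(\ref{rho})$ holds at time $T - \tau_{k}$ with $\rho_{k} = \sqrt{\tau_{k}} |\log \tau_{k}|^{-\kappa}$. Since $\frac{2}{d - 6} \leq 2$, we may choose $\gamma$ close to $d$ and $\epsilon$ small so that
\begin{equation}
p := 2 \kappa (1 - \epsilon) > \max \Big\{ 2, \frac{1}{\sigma} \Big\}.
\end{equation}
By $(\ref{adm})$ and Lemma $\ref{lneck}$, with $Z = Z_{k}$,
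\begin{equation}
n(\tau_{k}) \leq m_{0} - \eta, \qquad v(\tau_{k}) \leq b_{k} := C |\log \tau_{k}|^{-p}.
\end{equation}
For large $k$, Lemma $\ref{lback}$ applies under condition (a). It gives $v(\tau) \lesssim b_{k} + \tau$ and $n(\tau) \leq m_{0}$ on $[\tau_{k}, \tau_{\ast}]$, where $\tau_{\ast}$ does not depend on $k$. For fixed $\tau$, both $v(\tau)$ and $n(\tau)$ depend continuously on $Z$. Letting $k \rightarrow \infty$ gives $(\ref{crit})$, so (i) holds.\medskip

It remains to show that unstable blowup is of type (i). By lower semicontinuity, instability means that there are solutions $u_{k}$ with $u_{k}(0) \rightarrow u_{0}$ in $H^{1}$ and $T_{k} \geq T + h_{0}$, for some $h_{0} > 0$. Fix any $\mu$, $\gamma$, and $\epsilon$. Let $\tau < h_{0}$ be small, and put $R = \sqrt{\tau/H}$. Take $t_{1}$ close to $T$, $\rho = 2 \rho_{\mu}(t_{1})$, and $Z$ as in Definition $\ref{drho}$.

For large $k$, $(\ref{adm})$ holds for $u_{k}$ at time $t_{1}$ with $\frac{\eta}{2}$ in place of $\eta$, and $u_{k}$ exists on $[t_{1} - \tau, t_{1} + \tau]$. By Lemma $\ref{lneck}$, Theorem $\ref{tkey}$ applies to $u_{k}$ at time $t_{1}$ with $h = \tau$ and $y \lesssim (\rho/R)^{2 - 2 \epsilon} + \tau$. Use $(\ref{kV})$, $(\ref{kN})$, and $(\ref{basic})$ at time $t_{1} - \tau$, and let $k \rightarrow \infty$. This shows that $u$ satisfies
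\begin{equation}\label{harn}
V_{2R}(t_{1} - \tau) \lesssim \rho^{2 - 2 \epsilon} \tau^{\epsilon} + \tau^{2}, \qquad N_{R/2}(t_{1} - \tau) \leq m_{0}.
\end{equation}
Now let $t_{1} \nearrow T$, so that $\rho \rightarrow 0$ and $z_{j} \rightarrow a_{j}$. Since $\frac{R}{2} \leq R(\tau) \leq R$, we obtain $(\ref{crit})$, and hence (i). This proves Theorem $\ref{tmain}$. $\Box$

\section{Proof of Theorem $\ref{tone}$}
Take $J = 1$, $r_{0} = \infty$, $M_{0} = 2 M(Q)$, and $m_{0} = M(Q) - 2 \eta$. Then $\E = \max \{ E(u), 0 \}$. Since $u$ blows up, $M(u) \geq M(Q)$, and in particular $m_{0} > 0$. Let $\lambda(t) = \| \nabla u(t) \|_{L^{2}}^{-1}$.

By Lemma $\ref{lgn}$, there is $L_{0} = L_{0}(d, \eta)$ such that whenever $\E \lambda(t)^{2} \leq L_{0}^{-1}$, some ball $B_{t} = B(x(t), L_{0} \lambda(t))$ satisfies
\begin{equation}\label{core}
\int_{B_{t}} |u(t)|^{2} \geq M(Q) - \eta, \qquad \text{and therefore} \qquad \int_{\R^{d} \setminus B_{t}} |u(t)|^{2} \leq m_{0} - \eta.
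\end{equation}
In particular,
\begin{equation}\label{core2}
N_{4 L_{0} \lambda(t)}(t) \leq m_{0} - \eta \qquad \text{when} \qquad Z = \{ x(t) \}.
\end{equation}
Conversely, suppose $Z$ is any single point and $N_{R}(t) \leq m_{0}$. Then $\{ \delta \leq \frac{R}{2} \}$ contains mass at least $2 \eta$. By the Cauchy--Schwarz and Hardy inequalities, $\eta^{2} \lesssim V_{R}(t) \| \nabla u(t) \|_{L^{2}}^{2}$. That is,
\begin{equation}\label{lam}
N_{R}(t) \leq m_{0} \qquad \Longrightarrow \qquad \lambda(t)^{2} \lesssim V_{R}(t).
\end{equation}

We claim that condition (b) of Lemma $\ref{lback}$ holds. Suppose $N_{R}(t) \leq m_{0}$ and $R^{-2} V_{R}(t) + \E R^{2} \leq c_{\ast}$, with $c_{\ast}$ small. By $(\ref{lam})$, $B_{t}$ is defined and has diameter less than $\frac{R}{8}$. The mass in $\{ \delta \geq \frac{R}{8} \}$ is at most $m_{0} + C c_{\ast} < M(Q) - \eta$, so $B_{t}$ meets $\{ \delta < \frac{R}{8} \}$. Hence $B_{t} \subset \{ \delta \leq \frac{R}{4} \}$, and $(\ref{core})$ gives $N_{R}(t) \leq m_{0} - \eta$, as claimed.

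Now suppose that $(\ref{slow})$ fails along a sequence $t_{k} = T - \tau_{k} \nearrow T$, for some $\kappa > \frac{1}{d - 6}$. Choose $\gamma$ and $\epsilon$ so that $p = 2 \kappa (1 - \epsilon) > \frac{1}{\sigma}$. With $Z = \{ x(t_{k}) \}$, $(\ref{core2})$ and Lemma $\ref{lneck}$ give, for large $k$,
\begin{equation}
n(\tau_{k}) \leq m_{0} - \eta, \qquad v(\tau_{k}) \leq b_{k} := C |\log \tau_{k}|^{-p}.
\end{equation}
By Lemma $\ref{lback}$ under condition (b), and $(\ref{lam})$, $\lambda(T - \tau)^{2} \lesssim b_{k} \tau + \E \tau^{2}$ on $[\tau_{k}, \tau_{\ast}]$. Letting $k \rightarrow \infty$,
\begin{equation}
\lambda(T - \tau)^{2} \lesssim \E \tau^{2}, \qquad 0 < \tau \leq \min \Big\{ \frac{T}{2}, \frac{c}{\E} \Big\}.
\end{equation}
Since $\lambda > 0$, it follows that $E(u) > 0$, and that $(\ref{fast})$ holds with a constant depending on $d$, $\eta$, and $\kappa$. But then $(\ref{slow})$ also fails for $\kappa = 2$. Repeating the argument with that value removes the dependence on $\kappa$. This proves the dichotomy.\medskip

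Finally, suppose $u$ is of type (ii) and $u_{k}(0) \rightarrow u_{0}$ in $H^{1}$. After decreasing $\eta$, we may assume $M(u_{k}) \leq 2 M(Q) - 4 \eta$. If $T_{k} \geq T + h_{0}$ along a subsequence, then the proof of $(\ref{harn})$ applies with $(\ref{core2})$ in place of $(\ref{adm})$ and $\rho = L_{0} \lambda(t_{1})$. By $(\ref{lam})$, for small $\tau$,
\begin{equation}
\lambda(t_{1} - \tau)^{2} \lesssim \lambda(t_{1})^{2 - 2 \epsilon} \tau^{\epsilon} + \tau^{2}.
\end{equation}
Letting $t_{1} \nearrow T$ gives $\lambda(T - \tau) \lesssim \tau$, which contradicts $(\ref{slow})$. Thus $T_{k} \rightarrow T$.

If infinitely many $u_{k}$ were of type (i), we could pass to the limit in $(\ref{fast})$, because $c$ is uniform and $E(u_{k})$ is bounded. This would again give $\lambda(T - \tau) \lesssim \tau$. So $u_{k}$ is of type (ii) for all large $k$, which proves Theorem $\ref{tone}$. $\Box$

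\section{Proof of Theorem $\ref{tcomp}$}
Keep the notation of the previous section, with any fixed $\gamma$ and $\epsilon$. In Theorem $\ref{tz}$ there is now a single point $a$, which carries the mass $m = M(u) - M(u^{\ast}) \geq M(Q)$. We first locate this mass at the self-similar scale.

\begin{lemma}\label{lwin}
For $A$ sufficiently large and $t_{0} = T - \tau$ close to $T$,
\begin{equation}\label{win}
\int_{|x - x(t_{0})| \leq 3 A \sqrt{\tau}} |u(t_{0}, x)|^{2} dx \geq m - \frac{C}{A}.
\end{equation}
\end{lemma}
\begin{proof}
Let $Z = \{ x(t_{0}) \}$ and $h = \frac{\tau}{2}$. By $(\ref{ss})$, $\lambda(t_{0}) \lesssim \sqrt{\tau}$. By $(\ref{basic})$ and the pigeonhole principle, there is $R$ with
\begin{equation*}
\max \{ 4 L_{0} \lambda(t_{0}), R(\tau) \} \leq R \lesssim \sqrt{\tau}
\end{equation*}
for which $(\ref{hyp})$ holds, and for which $C \sqrt{y} \leq \eta$ in $(\ref{kN})$. By $(\ref{core2})$, $N_{R}(t) \leq m_{0}$ for $|t - t_{0}| \leq h$. Thus $B_{t}$ meets $\{ \delta \leq \frac{R}{2} \}$, and $|x(t) - x(t_{0})| \lesssim \sqrt{\tau}$.

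Summing over the times $T - (\frac{3}{4})^{k} \tau$ shows that $x(t)$ converges, necessarily to $a$, and that $|x(t_{0}) - a| \lesssim \sqrt{\tau}$. Applying $(\ref{kD})$ at each of these times, together with the Cauchy--Schwarz inequality, gives for $A$ large
\begin{equation}
\int_{t_{0}}^{T} \| \nabla u(t) \|_{L^{2}(|x - a| \geq A \sqrt{\tau})} dt \lesssim \sum_{k \geq 0} \Big( \frac{3}{4} \Big)^{k/2} \sqrt{\tau} \lesssim \sqrt{\tau}.
\end{equation}
By $(\ref{vir})$, the quantity $\int \chi(\frac{|x - a|}{A \sqrt{\tau}}) |u(t)|^{2}$ varies by $O(\frac{1}{A})$ on $[t_{0}, T)$. Its limit at $T$ is at least $m$, which proves $(\ref{win})$.
\end{proof}

Let $t_{n} = T - \tau_{n} \nearrow T$, $\lambda_{n} = \lambda(t_{n})$, and $x_{n} = x(t_{n})$. Passing to a subsequence, we may assume that $\lambda_{n}^{2}/\tau_{n}$ converges, and that
\begin{equation}
f_{n} := \lambda_{n}^{d/2} u(t_{n}, \lambda_{n} x + x_{n}) \rightharpoonup \phi \qquad \text{weakly in} \qquad H^{1}.
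\end{equation}
The convergence is strong in $L_{loc}^{2}$. We claim that $M(\phi) \geq m$. If the limit of $\lambda_{n}^{2}/\tau_{n}$ is positive, this follows from Lemma $\ref{lwin}$.

Otherwise, take $Z = \{ x_{n} \}$ and $R_{n} = R(\tau_{n})$. For a large fixed $B$, apply Lemma $\ref{lneck}$ at each of the radii $2^{-i} R_{n} \geq B \lambda_{n}$, $i \geq 0$, and sum. By $(\ref{basic})$,
\begin{equation}
\int_{B \lambda_{n} \leq |x - x_{n}| \leq R_{n}} |u(t_{n})|^{2} \lesssim \frac{1}{B} + \E \tau_{n}.
\end{equation}
Lemma $\ref{lneck}$ also shows that $y \rightarrow 0$ at the radius $R_{n}$. By $(\ref{kann})$, for fixed $A$, the mass in $\{ R_{n} \leq |x - x_{n}| \leq 3 A \sqrt{\tau_{n}} \}$ tends to zero. Combining this with $(\ref{win})$ gives $M(\phi) \geq m - \frac{C}{A} - \frac{C}{B}$, which proves the claim.

Since $\lambda_{n} \rightarrow 0$, the rescalings of $u^{\ast}$ converge weakly to zero. Therefore the rescalings of $u(t_{n}) - u^{\ast}$ converge weakly to $\phi$. Their masses tend to $M(u) - M(u^{\ast}) = m \leq M(\phi)$, so $M(\phi) = m$ and the convergence is strong in $L^{2}$.

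Lastly, $E(f_{n}) = \lambda_{n}^{2} E(u) \rightarrow 0$. By the Brezis--Lieb lemma, $E(f_{n}) = E(\phi) + E(f_{n} - \phi) + o(1)$. Since $M(f_{n} - \phi) \rightarrow M(u) - m < M(Q)$, $(\ref{gn})$ gives $E(f_{n} - \phi) \geq 0$ for large $n$. Hence $E(\phi) \leq 0$, which proves Theorem $\ref{tcomp}$. $\Box$

\begin{thebibliography}{99}

\bibitem{BW} J. Bourgain and W. Wang, \emph{Construction of blowup solutions for the nonlinear Schr{\"o}dinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 25 (1997), 197--215.

\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr{\"o}dinger equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CW} T. Cazenave and F. Weissler, \emph{The Cauchy problem for the critical nonlinear Schr{\"o}dinger equation in $H^{s}$}, Nonlinear Anal. 14 (1990), 807--836.

\bibitem{Dod1} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr{\"o}dinger equation with mass below the mass of the ground state}, Adv. Math. 285 (2015), 1589--1618.

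\bibitem{Dod2} B. Dodson, \emph{The $L^{2}$ sequential convergence of a solution to the mass-critical NLS above the ground state}, arXiv:2101.09172.

\bibitem{Dod3} B. Dodson, \emph{A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton}, arXiv:2106.02723.

\bibitem{Fan} C. Fan, \emph{The $L^{2}$ weak sequential convergence of radial mass critical NLS solutions with mass above the ground state}, arXiv:1607.04194.

\bibitem{FMR} G. Fibich, F. Merle, and P. Rapha{\"e}l, \emph{Proof of a spectral property related to the singularity formation for the $L^{2}$ critical nonlinear Schr{\"o}dinger equation}, Phys. D 220 (2006), 1--13.

\bibitem{Gla} R. Glassey, \emph{On the blowing up of solutions to the Cauchy problem for nonlinear Schr{\"o}dinger equations}, J. Math. Phys. 18 (1977), 1794--1797.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

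\bibitem{KK} B. Kwak and S. Kwon, \emph{A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr{\"o}dinger equation}, arXiv:2602.21968.

\bibitem{MMRS} Y. Martel, F. Merle, P. Rapha{\"e}l, and J. Szeftel, \emph{Near soliton dynamics and singularity formation for $L^{2}$ critical problems}, arXiv:1412.2375.

\bibitem{MaR} Y. Martel and P. Rapha{\"e}l, \emph{Strongly interacting blow up bubbles for the mass critical nonlinear Schr{\"o}dinger equation}, Ann. Sci. {\'E}c. Norm. Sup{\'e}r. 51 (2018), 701--737.

\bibitem{Mer} F. Merle, \emph{Determination of blow-up solutions with minimal mass for nonlinear Schr{\"o}dinger equations with critical power}, Duke Math. J. 69 (1993), 427--454.

\bibitem{MR1} F. Merle and P. Rapha{\"e}l, \emph{The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr{\"o}dinger equation}, Ann. of Math. 161 (2005), 157--222.

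\bibitem{MR2} F. Merle and P. Rapha{\"e}l, \emph{Sharp upper bound on the blow-up rate for the critical nonlinear Schr{\"o}dinger equation}, Geom. Funct. Anal. 13 (2003), 591--642.

\bibitem{MR3} F. Merle and P. Rapha{\"e}l, \emph{On universality of blow-up profile for $L^{2}$ critical nonlinear Schr{\"o}dinger equation}, Invent. Math. 156 (2004), 565--672.

\bibitem{MR4} F. Merle and P. Rapha{\"e}l, \emph{Profiles and quantization of the blow up mass for critical nonlinear Schr{\"o}dinger equation}, Comm. Math. Phys. 253 (2005), 675--704.

\bibitem{MR5} F. Merle and P. Rapha{\"e}l, \emph{On a sharp lower bound on the blow-up rate for the $L^{2}$ critical nonlinear Schr{\"o}dinger equation}, J. Amer. Math. Soc. 19 (2006), 37--90.

\bibitem{MRS} F. Merle, P. Rapha{\"e}l, and J. Szeftel, \emph{The instability of Bourgain--Wang solutions for the $L^{2}$ critical NLS}, arXiv:1010.5168.

\bibitem{Naw} H. Nawa, \emph{Asymptotic and limiting profiles of blowup solutions of the nonlinear Schr{\"o}dinger equation with critical power}, Comm. Pure Appl. Math. 52 (1999), 193--270.

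\bibitem{OT} T. Ogawa and Y. Tsutsumi, \emph{Blow-up of $H^{1}$ solution for the nonlinear Schr{\"o}dinger equation}, J. Differential Equations 92 (1991), 317--330.

\bibitem{Rap} P. Rapha{\"e}l, \emph{Stability of the log-log bound for blow up solutions to the critical non linear Schr{\"o}dinger equation}, Math. Ann. 331 (2005), 577--609.

\bibitem{Tao} T. Tao, \emph{A global compact attractor for high-dimensional defocusing non-linear Schr{\"o}dinger equations with potential}, Dyn. Partial Differ. Equ. 5 (2008), 101--116.

\bibitem{Wei} M. Weinstein, \emph{Nonlinear Schr{\"o}dinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\bibitem{YRZ} K. Yang, S. Roudenko, and Y. Zhao, \emph{Blow-up dynamics and spectral property in the $L^{2}$-critical nonlinear Schr{\"o}dinger equation in high dimensions}, Nonlinearity 31 (2018), 4354--4392.

\bibitem{Zha} L. Zhang, \emph{Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr{\"o}dinger equation}, arXiv:2612.14629.

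\end{thebibliography}

\end{document}
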